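# A two-time Morawetz inequality and polynomial scattering bounds for the energy-critical wave–Hartree equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Miao, Zhang and Zheng proved that finite-energy solutions of $u_{tt}-\Delta u+(|x|^{-4}*u^2)u=0$ on $\mathbb R^{1+d}$, $d\ge5$, scatter. Their proof gives no explicit bound on the scattering norm. We bound this norm by a power of the energy $E$, with no symmetry assumption. For $d=5$ the bound is $CE^{1/2}$, as for free waves. We also prove large-data global existence and scattering for energy-supercritical potentials such as $|x|^{-4}\log^{1/2}(e+1/|x|)$, and polynomial bounds for the energy-critical power nonlinearity in all dimensions $d\ge4$. The main tool is an interaction Morawetz inequality that couples the solution at two independent times.

## 1. Introduction

We consider real solutions of
$$u_{tt}-\Delta u+(V*u^2)u=0,\qquad x\in\mathbb R^d,\quad d\ge5,\tag{H}$$
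with energy
$$E=\tfrac12\|\nabla_{t,x}u\|_2^2+\tfrac14\int (V*u^2)u^2\,dx.$$
The scattering norm is $\|u\|_S=\|u\|_{L^{2(d+1)/(d-2)}_{t,x}}$. For $V=|x|^{-4}$, let $\Lambda(E)$ be the supremum of $\|u\|_S$ over solutions of energy at most $E$.

### Previous results

Miao, Zhang and Zheng [MZZ] proved that for $V=|x|^{-4}$ all solutions with data in $\dot H^1\times L^2$ are global and scatter, and that $\Lambda(E)<\infty$. They argue by contradiction and concentration compactness. I know of no explicit bound for $\Lambda(E)$, and of no large-data scattering theorem for (H) with a more singular potential.

More is known for the power equation
$$u_{tt}-\Delta u+|u|^{4/(d-2)}u=0,\qquad E=\tfrac12\|\nabla_{t,x}u\|_2^2+\tfrac{d-2}{2d}\|u\|_{2d/(d-2)}^{2d/(d-2)}.\tag{P}$$
Global existence and scattering are classical [SS, BG, N]. Polynomial spacetime bounds are known for radial solutions [GSV]. Without symmetry the known bounds are of exponential type.

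* For $d=3$, Tao [T1] proved the bound $C(1+E)^{CE^{105/2}}$ and tentatively conjectured a polynomial one. He notes that Nakanishi's argument [N], which covers higher dimensions, also gives an exponential bound.
* Dodson [D] and Dodson–Looi [DL] used a truncated equal-time interaction Morawetz estimate. Their bounds are exponential and involve additional Sobolev norms.
* Logarithmically supercritical versions of (P) have been treated under radial or partial symmetry [T2, BD]. Without symmetry, Roy [R] treated a small power of $\log\log$.

### New results

Put $b_k=4d/(2d-k)$. A *solution* of (H) has $(u,u_t)\in C_t(\dot H^1\times L^2)$ and $u\in L^2_tL^{b_6}_x\cap L^4_tL^{b_5}_x$ on compact time intervals. The solutions of [MZZ] lie in this class. A solution is *regular* if in addition $\nabla_{t,x}u\in C_t\dot H^{1/2}$ and $\nabla u\in L^4_tL^{b_3}_x$ on compact time intervals. Implicit constants depend only on $d$ unless stated otherwise.

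**Theorem 1.** *Let $d\ge5$ and $V=|x|^{-4}$. Every datum in $\dot H^1\times L^2$ gives a unique global solution of (H). It scatters in both time directions and satisfies*
$$\iint_{\mathbb R^2}\iint_{\mathbb R^{2d}}\frac{u(t,x)^2|\nabla u(s,y)|^2}{|x-y|^4}\,dx\,dy\,dt\,ds+\big\||\nabla|^{\frac{5-d}2}(u^2)\big\|_{L^2_{t,x}}^2\lesssim E^2.\tag{1.1}$$
*If $2\le a\le\infty$ and $\frac1a+\frac db=\frac{d-2}2$, then*
$$\|u\|_{L^a_tL^b_x}\lesssim E^{1/2}(1+E)^{\theta(a)},\qquad\theta(a)=\max\Big\{0,\frac{2(d-1-a)}{a(d-3)}\Big\}.\tag{1.2}$$
*For $E\ge1$,*
$$E^{\frac{d-2}{2(d+1)}}\lesssim\Lambda(E)\lesssim E^{\frac12+\theta_d},\qquad\theta_d=\frac{d(d-5)}{(d+1)(d-3)}<1.\tag{1.3}$$

Thus $\Lambda$ grows polynomially. Next, consider the potentials
$$V(x)=g(|x|)|x|^{-4},\qquad g\in C^1(0,\infty),\quad g>0,\quad 0\le-rg'(r)\le\tfrac12g(r).\tag{G}$$
If $g$ is unbounded, (H) is energy-supercritical.

**Theorem 2.** *Let $d\ge5$. Assume (G) and*
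$$\int_0^1\frac{dr}{r\,g(r)^2}=\infty.\tag{1.4}$$
*Every datum in $(\dot H^1\cap\dot H^{3/2})\times H^{1/2}$ gives a unique global regular solution of (H). It scatters in this space in both time directions, and satisfies (1.1) with a constant independent of $g$.*

An example is $g(r)=\log^{1/2}(e+1/r)$.

For (P) we use the standard Strichartz solutions [SS, BCLPZ]. They are continuous in $\dot H^1\times L^2$ and conserve energy. On compact time intervals they satisfy $\|u\|_S<\infty$ and $|\nabla|^{1/2}u\in L^\kappa_{t,x}$, where $\kappa=\frac{2(d+1)}{d-1}$.

**Theorem 3.** *Every such solution of (P) satisfies*
$$\iint|u|^{\frac{2(d+1)}{d-2}}\,dx\,dt\lesssim\begin{cases}E^2,&d=4,5,\\(1+E)^{(d+1)(d-3)/6},&d\ge6.\end{cases}$$

This proves the analogue of Tao's conjecture in every dimension $d\ge4$. The argument does not cover $d=3$, and I do not determine the optimal exponents for large $E$.

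### Method

We integrate the momentum conservation law in time first. This gives a tensor on $\mathbb R^d$ whose divergence has $L^1$ norm $O(E)$, and which is nonnegative up to a scalar term. We then pair this tensor with itself through a kernel built from $2\times2$ minors.

The use of determinants of positive tensors with integrable divergence is inspired by Serre's compensated integrability [Se1]. His theorem does not apply directly, because the stress tensor of a wave is not positive [Se2]. Estimate (1.1) plays the role that the interaction Morawetz inequality of [CKSTT] plays for Schrödinger equations. We use neither concentration compactness nor the theorem of [MZZ].

## 2. A time-independent inequality

In this section $d\ge4$. Write
$$D(f_1,f_2)=\iint\frac{f_1(x)f_2(y)}{|x-y|^2}\,dx\,dy.$$
This form is positive semidefinite. It is bounded on $L^{d/(d-1)}$ by the Hardy–Littlewood–Sobolev (HLS) inequality. Let $\mathcal M$ be the set of functions $\nu\ge0$ with $\int_{B(x,R)}\nu\le R$ for all $x$ and $R$.

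The following lemma is an inequality of Fefferman–Phong type. We prove it using Hedberg's splitting [He].

**Lemma 2.1.** *If $\nu\in\mathcal M$ and $v\in\dot H^1$, then $\|(|x|^{-2}*\nu)v\|_2\lesssim\|\nabla v\|_2$.*

*Proof.* By truncation, mollification and Fatou's lemma, we may assume $\nu,v\in C_c^\infty$ and $\nu\ne0$. Put $U_s=|x|^{-s}*\nu$. For $1<s<7/2$ and $\delta>0$,
$$U_s\le\delta^{7/2-s}U_{7/2}+C_s\delta^{1-s}.$$
Choosing $\delta=U_{7/2}^{-2/5}$ gives $U_s\lesssim_s U_{7/2}^{2(s-1)/5}$. Hence $U_2^2U_{3/2}\lesssim U_{7/2}$. The function $U=U_{3/2}$ satisfies $-\Delta U=\frac32(d-\frac72)U_{7/2}$. Therefore
$$\int U_2^2v^2\lesssim\int\frac{-\Delta U}{U}v^2=\int\Big(2v\nabla v\cdot\frac{\nabla U}U-v^2\frac{|\nabla U|^2}{U^2}\Big)\le\int|\nabla v|^2.\qquad\square$$

**Proposition 2.2.** *Let $P$ be an $L^1$ field of nonnegative symmetric matrices on $\mathbb R^d$, and let $\mu=\operatorname{tr}P$. Let $\ell\in L^1$ and $0\le m\in L^{d/(d-2)}$. Suppose that, in distributions,*
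$$\operatorname{div}(P+\ell\,\mathrm{Id})=p,\qquad\ell=q-\tfrac14\Delta m,\tag{2.1}$$
*where*
$$\|p\|_1+\|q\|_{d/(d-1)}+\sup_{\nu\in\mathcal M}D(|q|,\nu)\le\mathcal E.\tag{2.2}$$

*(a) If $d\ge5$, then $\int(|x|^{-4}*m)\mu\lesssim\mathcal E^2$.*

*(b) If $d=4$ and $k:=\mu+2\ell\ge0$, then $\int m(\mu+k)\lesssim\mathcal E^2$.*

*Proof.* Convolution with a nonnegative even mollifier preserves the hypotheses. By Fatou's lemma it suffices to treat mollified data. All functions are then smooth and bounded, and $T:=P+\ell\,\mathrm{Id}$ lies in $W^{1,1}$.

Taking $\nu=c|\cdot-x|^{1-d}$ in (2.2) gives $\||z|^{-1}*|q|\|_\infty\lesssim\mathcal E$. We shall use
$$F*\ell=F*q-\tfrac14(\Delta F)*m\tag{2.3}$$
for locally integrable kernels with $|\nabla^jF(z)|\lesssim|z|^{-1-j}$ at infinity, $j\le2$. Here $\Delta F$ is the distributional Laplacian. To justify (2.3), cut $F$ off at radius $L$. The error at $x$ is $O(L^{-3}\int_{B(x,2L)}m)=O(L^{-1})$.

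Below, $z=x-y$, $r=|z|$, $\omega=z/r$ and $\Pi=\mathrm{Id}-\omega\otimes\omega$.

*Step 1: the classical Morawetz bounds.* Fix $x$ and let $\varphi(y)=(R^2+r^2)^{1/2}$. Then $|\nabla\varphi|\le1$, $0\le\Delta\varphi\le d/r$, and
$$\nabla^2\varphi=\frac{R^2\mathrm{Id}+r^2\Pi}{\varphi^3},\qquad-\Delta^2\varphi=\frac{(d-1)(d-3)}{\varphi^3}+\frac{6(d-3)R^2}{\varphi^5}+\frac{15R^4}{\varphi^7}.$$
Testing (2.1) against $\nabla\varphi$ and using (2.3) gives
$$\int P:\nabla^2\varphi+\frac14\int m(-\Delta^2\varphi)=-\int p\cdot\nabla\varphi-\int q\,\Delta\varphi\lesssim\mathcal E.$$
We use this for each $R$, and also let $R\to0$. Uniformly in $x$ and $R$,
$$\frac1R\int_{B(x,R)}\mu+\int\frac{\operatorname{tr}(\Pi P(y))}r\,dy+\int\frac{m(y)}{r^3}\,dy\lesssim\mathcal E.\tag{2.4}$$
The function $\Delta(z/r^2)=O(r^{-3})$ is locally integrable. So (2.3) and (2.4) give
$$\|(z/r^2)*\ell\|_\infty\lesssim\mathcal E.\tag{2.5}$$

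*Step 2: a bilinear identity.* For symmetric matrices $S,S'$ define
$$K_z(S,S')=\frac{\operatorname{tr}(\Pi S)\operatorname{tr}(\Pi S')-\operatorname{tr}(\Pi S\Pi S')}{r^2},\qquad Z_S(z)=\frac z{r^2}\operatorname{tr}(\Pi S).$$
We claim that, with summation over repeated indices,
$$K_z(S,S')=S:\nabla Z_{S'}+S':\nabla Z_S-S_{ij}S'_{kl}\,\partial_i\partial_k(\omega_j\omega_l).\tag{2.6}$$

By bilinearity we may take $S=w\otimes w$ and $S'=v\otimes v$. Put
$$\alpha=\omega\cdot v,\quad\beta=\omega\cdot w,\quad v'=\Pi v,\quad w'=\Pi w,\quad c=v'\cdot w'.$$
The directional derivatives are
$$\partial_wr=\beta,\quad r\partial_w\beta=|w'|^2,\quad r\partial_w\alpha=c,\quad r\partial_w|v'|^2=-2\alpha c,\quad r\partial_wc=-\beta c-\alpha|w'|^2,$$
and symmetrically for $\partial_v$. The right side of (2.6) equals
$$\partial_w\frac{\beta|v'|^2}r+\partial_v\frac{\alpha|w'|^2}r-\partial_w\frac{\beta|v'|^2+\alpha c}r=\partial_v\frac{\alpha|w'|^2}r-\partial_w\frac{\alpha c}r.$$
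Moreover,
$$r^2\partial_v\frac{\alpha|w'|^2}r=|v'|^2|w'|^2-2\alpha\beta c-\alpha^2|w'|^2,\qquad r^2\partial_w\frac{\alpha c}r=c^2-2\alpha\beta c-\alpha^2|w'|^2.$$
Their difference is $|v'|^2|w'|^2-c^2=r^2K_z(S,S')$, which proves (2.6). This formula also shows that $K_z(S,S')\ge0$ whenever $S,S'\ge0$. Only functions homogeneous of degree $0$ or $-1$ were differentiated, so (2.6) also holds in distributions on $\mathbb R^d$.

Define the symmetric form
$$Q(T_1,T_2)=\iint K_{x-y}(T_1(x),T_2(y))\,dx\,dy.$$
It converges absolutely on $L^1\cap L^\infty$. Define also
$$X(x)=\int Z_{T(y)}(x-y)\,dy=\int\frac z{r^2}\operatorname{tr}(\Pi P(y))\,dy+(d-1)\Big(\frac z{r^2}*\ell\Big)(x).$$
By (2.4) and (2.5), $\|X\|_\infty\lesssim\mathcal E$. Insert (2.6) into $Q(T,T)$. Since $\nabla Z_S$ is even, each of the first two terms contributes $\int T:\nabla X$. Integrating by parts and using $\operatorname{div}T=p$, we get
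$$Q(T,T)=-2\int p\cdot X+\iint(\omega\cdot p(x))(\omega\cdot p(y))\,dx\,dy=O(\mathcal E^2).\tag{2.7}$$

*Step 3: the scalar part has a good sign.* We have
$$K_z(\mathrm{Id},S)=(d-2)\frac{\operatorname{tr}(\Pi S)}{r^2},\qquad\frac{2\Pi}{r^2}=\frac{\mathrm{Id}}{r^2}+\nabla\frac z{r^2}.$$
Thus $Q(\ell\,\mathrm{Id},\ell\,\mathrm{Id})=(d-1)(d-2)D(\ell,\ell)$. Using $\operatorname{div}T=p$ again,
$$\frac2{d-2}Q(\ell\,\mathrm{Id},T)=D(\ell,\mu)+d\,D(\ell,\ell)+\iint\ell(x)\frac{z\cdot p(y)}{r^2}\,dx\,dy.$$
The last integral is $O(\mathcal E^2)$ by (2.5). Since
$$Q(T,T)=Q(P,P)+2Q(\ell\,\mathrm{Id},T)-Q(\ell\,\mathrm{Id},\ell\,\mathrm{Id}),$$
equation (2.7) becomes
$$Q(P,P)+(d-2)\big[D(\ell,\mu)+D(\ell,\ell)\big]=O(\mathcal E^2).\tag{2.8}$$
Here $Q(P,P)\ge0$ and $D(\ell,\ell)\ge0$. By (2.3),
$$r^{-2}*\ell=r^{-2}*q+\Psi,\qquad\Psi=\begin{cases}\frac{d-4}2\,r^{-4}*m,&d\ge5,\\\pi^2m,&d=4.\end{cases}$$
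By (2.4), $\mu/(C\mathcal E)\in\mathcal M$. Hence $|D(q,\mu)|\lesssim\mathcal E^2$ by (2.2), and (2.8) gives
$$\int\Psi\mu+D(\ell,\ell)\lesssim\mathcal E^2.$$
This proves (a). For (b), note in addition that
$$\pi^2\int m\ell=D(\ell,\ell)-D(q,\ell)\lesssim\mathcal E^2,$$
by Cauchy–Schwarz for $D$ and the bound $D(q,q)\lesssim\|q\|_{d/(d-1)}^2$. $\square$

## 3. Local theory for (H)

Write $\Box=\partial_t^2-\Delta$. We use the following Strichartz estimates [GV, KT], with $d\ge5$ and $(a,b)$ as in Theorem 1:
$$\|\nabla_{t,x}u\|_{L^\infty L^2}+\|u\|_{L^aL^b}\lesssim\|\nabla_{t,x}u(t_0)\|_2+\|\Box u\|_{L^1L^2},\tag{3.1}$$
$$\|\nabla_{t,x}u\|_{L^\infty\dot H^{1/2}}+\|\nabla u\|_{L^4L^{b_3}}\lesssim\|\nabla_{t,x}u(t_0)\|_{\dot H^{1/2}}+\|\nabla\Box u\|_{L^{4/3}L^{b_3'}}.\tag{3.2}$$

Under (G), $g(r)\le g(1)r^{-1/2}$ for $r\le1$. So for $0<\delta\le1$,
$$V\le g(\delta)|x|^{-4}+V^\delta,\qquad V^\delta:=V1_{|x|<\delta},\qquad\|V^\delta\|_{d/5}\lesssim g(1)\delta^{1/2}.\tag{3.3}$$
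Let $(G,k,c_G)$ be either $(|x|^{-4},5,1)$ or $(V^\delta,7,g(1)\delta^{1/2})$. Duality and Hölder's inequality, with HLS in the first case and Young's inequality in the second, give
$$\begin{aligned}\|(G*|v_1v_2|)v_3\|_2&\lesssim c_G\|v_1\|_{b_k}\|v_2\|_{b_k}\|v_3\|_{b_6},\\\|(G*|v_1v_2|)v_3\|_{b_3'}+\|(G*|v_1v_3|)v_2\|_{b_3'}&\lesssim c_G\|v_1\|_{b_k}\|v_2\|_{b_k}\|v_3\|_{b_3}.\end{aligned}\tag{3.4}$$
Indeed, in each line the reciprocals of the four exponents, including that of the dual function, add up to $2-\frac{k+3}{2d}$. Also $\|v\|_{b_7}\lesssim\|\nabla v\|_{b_3}$ by Sobolev embedding.

Write $f=(V*u^2)u$. By (3.1)–(3.4), the Duhamel map is a contraction on a small ball for short times. For $V=|x|^{-4}$ we use the norm of $L^2L^{b_6}\cap L^4L^{b_5}$. In the setting of Theorem 2 we add $\|\nabla u\|_{L^4L^{b_3}}$. This gives a unique maximal solution, respectively a unique maximal regular solution, with $f\in L^1L^2$ locally in time.

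Duhamel's formula gives the usual criterion.

> **Continuation criterion.** Let $[0,T_+)$ be the forward lifespan. Suppose that $f\in L^1L^2$ on $[0,T_+)$ and, for regular solutions, also that $\nabla f\in L^{4/3}L^{b_3'}$ there. Then $T_+=\infty$, and $u$ scatters in the data space.

The energy is finite by (3.3), HLS, Young and Sobolev, and it is conserved. To see conservation, note that
$$\tfrac12\tfrac d{dt}\|\nabla_{t,x}u\|_2^2=-\int fu_t,\qquad\tfrac14\tfrac d{dt}\int(V_\varepsilon*u^2)u^2=\int(V_\varepsilon*u^2)uu_t,$$
where $V_\varepsilon=\min(V,1/\varepsilon)$. Integrate in time and let $\varepsilon\to0$ by dominated convergence.

## 4. The two-time Morawetz inequality

Let $u$ be one of the solutions of (H) just constructed, or a solution of (P). Let $f$ denote its nonlinearity, let $\rho=u^2$, and let $I=[t_0,t_1]$ be a compact subinterval of the lifespan.

We first write the nonlinear force as the divergence of a nonnegative tensor $N$. For (P), set $N=\frac1d|u|^{2d/(d-2)}\mathrm{Id}$, so that $\operatorname{tr}N=uf$. For (H), use the Irving–Kirkwood stress [IK]:
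$$N(t,\xi)=\frac14\int_0^1\!\!\int\frac{z\otimes z}{|z|^2}\,\widetilde V(z)\,\rho(t,\xi+(1-\tau)z)\,\rho(t,\xi-\tau z)\,dz\,d\tau,\qquad\widetilde V=-z\cdot\nabla V.$$
By (G), $4V\le\widetilde V\le\frac92V$. Hence $N\ge0$ and $\int\operatorname{tr}N\lesssim E$. For every Borel function $\Phi\ge0$,
$$\int\Phi\operatorname{tr}N\ge\iint V(x-y)\rho(x)\rho(y)\int_0^1\Phi(y+\tau(x-y))\,d\tau\,dx\,dy.\tag{4.1}$$

**Lemma 4.1.** *Define*
$$P=\int_I(\nabla u\otimes\nabla u+N)\,dt,\qquad\ell=\frac12\int_I(u_t^2-|\nabla u|^2-uf)\,dt,\qquad m=\int_Iu^2\,dt,$$
$$p=\big[u_t\nabla u\big]_{t_0}^{t_1},\qquad q=\tfrac12\big[uu_t\big]_{t_0}^{t_1}.$$
*These satisfy the hypotheses of Proposition 2.2 with $\mathcal E=C_dE$.*

*Proof.* The integrability conditions follow from the energy bound and Sobolev embedding. Lemma 2.1 gives $D(|uu_t|,\nu)\lesssim\|\nabla u\|_2\|u_t\|_2$ for $\nu\in\mathcal M$. With Hölder and Sobolev, this proves (2.2).

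For a finite-energy solution of $\Box u=-f$ with $f\in L^1L^2$, mollification justifies
$$\partial_t(uu_t)=u_t^2-|\nabla u|^2-uf+\tfrac12\Delta(u^2),\tag{4.2}$$
$$\partial_t(u_t\nabla u)=\operatorname{div}\big(\nabla u\otimes\nabla u+\tfrac12(u_t^2-|\nabla u|^2)\mathrm{Id}\big)-f\nabla u.\tag{4.3}$$
Integrating over $I$ gives (2.1), provided that for all $X\in C_c^\infty(\mathbb R^d;\mathbb R^d)$,
$$\int_I\!\int f\big(X\cdot\nabla u+\tfrac12u\operatorname{div}X\big)=\int_I\!\int N:\nabla X.\tag{4.4}$$

For (H), the spatial integral on the left is
$$\frac12\int(V*\rho)\operatorname{div}(\rho X)=-\frac14\iint(X(x)-X(y))\cdot\nabla V(x-y)\rho(x)\rho(y)\,dx\,dy.$$
This equality holds for $V_\varepsilon$ by integration by parts and symmetrization. It passes to the limit by dominated convergence, since $f\in L^1L^2$ and $|z||\nabla V|\lesssim V$. Writing $X(x)-X(y)$ as an integral along the segment from $y$ to $x$ gives (4.4).

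For (P), apply (4.2) and (4.3) to the spatial mollification $u_\varepsilon$, whose source is $f(u)_\varepsilon$. Since $|\nabla|^{1/2}u\in L^\kappa_{t,x}$, we have $\|u(\cdot+h)-u\|_{L^\kappa_{t,x}}=o(|h|^{1/2})$. Since also $|u|^{4/(d-2)}\in L^{(d+1)/2}_{t,x}$, it follows that
$$\|f(u)_\varepsilon-f(u_\varepsilon)\|_{L^{\kappa'}_{t,x}}=o(\varepsilon^{1/2}),\qquad\|\nabla u_\varepsilon\|_{L^\kappa_{t,x}}=O(\varepsilon^{-1/2}).$$
So $f(u)_\varepsilon\nabla u_\varepsilon\to\frac{d-2}{2d}\nabla|u|^{2d/(d-2)}$ in distributions. The other terms converge by continuity in the energy space. Since $\frac12-\frac{d-2}{2d}=\frac1d$, we obtain (4.2) and (2.1). $\square$

For $d\ge5$, Proposition 2.2(a) now gives
$$\int\Omega\,\mu\,dx\lesssim E^2,\qquad\Omega=|x|^{-4}*m,\qquad\mu=\int_I(|\nabla u|^2+\operatorname{tr}N)\,dt.\tag{4.5}$$
The constant is independent of $I$ and $g$. This bounds the first term of (1.1).

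## 5. From two times to one

**Proposition 5.1.** *For $d\ge5$ and $u$ as in Section 4,*
$$\int_I\big\||\nabla|^{\frac{5-d}2}\rho\big\|_2^2\,dt\lesssim E^2,\qquad\|u\|_{L^{d-1}_tL_x^{2(d-1)/(d-3)}(I\times\mathbb R^d)}\lesssim E^{1/2}.\tag{5.1}$$
*The constants are independent of $I$ and $g$.*

*Proof.* On the set of balls $B=B(x_0,R)$ use the measure $d\sigma=R^{-d-5}\,dx_0\,dR$. By Tonelli's theorem and scaling, for $F\ge0$ and $\lambda>0$,
$$\int\Big(\iint_{\lambda B\times\lambda B}F\Big)d\sigma=c_{d,\lambda}\iint\frac{F(x,y)}{|x-y|^4}\,dx\,dy.\tag{5.2}$$

Put $\eta(t)=\int_Bu^2$ and $\zeta(t)=\int_B|\nabla u|^2$. Let $\phi\ne0$ be a smooth radial bump supported in the unit ball, and let $\phi_R=R^{-d}\phi(\cdot/R)$. By Plancherel,
$$\big\||\nabla|^{\frac{5-d}2}\rho\big\|_2^2=c\int_0^\infty R^{d-6}\|R\nabla(\phi_R*\rho)\|_2^2\,dR.$$
Placing the derivative on either factor gives $|R\nabla(\phi_R*\rho)(x_0)|^2\lesssim R^{-2d}\eta\min(\eta,R^2\zeta)$. So for the first estimate it suffices to show that
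$$\int\Gamma\,d\sigma\lesssim E^2,\qquad\Gamma(B):=R^{-1}\int_I\eta\min(\eta,R^2\zeta)\,dt.$$

Set
$$\Omega_B=\int\frac{m(y)\,dy}{(R+|x_0-y|)^4},$$
so that $\Omega_B\le\Omega$ everywhere on $B$. For (H), call $B$ *strong* if $R\,g(2R)\Omega_B>1$, and *weak* otherwise. For (P), call every ball weak.

*Strong balls.* Since $g$ is nonincreasing and $B$ is convex,
$$\Gamma\le g(2R)\Omega_B\int_I\eta^2dt\le\int_I\iint_{B\times B}g(|x-y|)\rho(x)\rho(y)\int_0^1\Omega(y+\tau(x-y))\,d\tau\,dx\,dy\,dt.$$
By (5.2), (4.1) and (4.5), the strong balls contribute $O(E^2)$.

*Weak balls.* Take a smooth cutoff with $1_B\le\chi\le1_{2B}$ and $|\Delta\chi|\lesssim R^{-2}$. Put
$$h(t)=\int\chi u^2,\quad H=\max_Ih,\quad h_\partial=h(t_0)+h(t_1),\quad M=\int_{4B}m,\quad A=\int_{4B}\mu.$$
By (4.2), $h'$ is absolutely continuous and
$$h''=2\int\chi(u_t^2-|\nabla u|^2-uf)+\int u^2\Delta\chi.$$
We claim that
$$L:=\int_I(h'')_-\,dt\lesssim A+R^{-2}M+R^{-1}H.\tag{5.3}$$

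Only the term $\int_I\int\chi uf$ needs comment. For (P) it is at most $A$. For (H), split the convolution at $|x-y|=2R$. If $x\in2B$ and $|x-y|\le2R$, the segment from $x$ to $y$ lies in $4B$. By (4.1), this part is at most $A$. If $x\in2B$ and $|x-y|>2R$, then
$$V(x-y)\lesssim g(2R)(R+|x_0-y|)^{-4}.$$
This part is therefore $\lesssim Hg(2R)\Omega_B\le H/R$, which proves (5.3).

Suppose that $H>2h_\partial$. Then $h$ attains its maximum at an interior time $t_*$, where $h'(t_*)=0$. So $h(t)\ge H-L(t-t_*)$ on $[t_*,t_1]$. Since $h(t_1)<H/2$, we have $L>0$ and $[t_*,t_*+H/(2L)]\subset I$. On this interval $h\ge H/2$. Hence $H^2\le4L\int_Ih\le4LM$.

Combining this with (5.3), we obtain in all cases
$$H\lesssim h_\partial+(MA)^{1/2}+M/R.$$
Now $\Gamma\le R^{-1}H\min(M,R^2A)$. The minimum is at most $R(MA)^{1/2}$ and at most $R^2A$. Thus
$$\Gamma\lesssim MA+h_\partial^2.$$
By (5.2) and (4.5), $\int MA\,d\sigma\lesssim E^2$. By (5.2), HLS and Sobolev,
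$$\int h_\partial^2\,d\sigma\lesssim\|\nabla u(t_0)\|_2^4+\|\nabla u(t_1)\|_2^4\lesssim E^2.$$
This proves the first estimate in (5.1).

For $d=5$ the two estimates coincide. For $d\ge6$, put $s=(d-5)/2$ and argue as in [TVZ]. Let $\psi_\lambda$, $\lambda\in2^{\mathbb Z}$, be Littlewood–Paley kernels. Then $|\psi_\lambda*u|^2\lesssim|\psi_\lambda|*\rho$ and $\sum_\lambda\lambda^{-s}|\psi_\lambda(x)|\lesssim|x|^{s-d}$. The square function estimate gives
$$\||\nabla|^{-s/2}u\|_4^2\lesssim\||\nabla|^{-s}\rho\|_2.$$
Interpolating with $\dot H^1$ yields
$$\|u\|_{2(d-1)/(d-3)}^{d-1}\lesssim\||\nabla|^{-s/2}u\|_4^4\,\|\nabla u\|_2^{d-5}\lesssim E^{(d-5)/2}\||\nabla|^{-s}\rho\|_2^2.$$
Integrating in time finishes the proof. $\square$

Let $U=|x|^{-4}*u^2=c|\nabla|^{4-d}\rho$. Since $\dot H^{(d-3)/2}\subset L^{2d/3}$, Proposition 5.1 gives, over the whole lifespan,
$$\|U\|_{L^2_tL^{2d/3}_x}\lesssim E.\tag{5.4}$$

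## 6. Proof of Theorem 1

Let $\varepsilon=\varepsilon(d)$ be small. By (5.4), the lifespan splits into $O(1+E^2)$ intervals on which $\|U\|_{L^2L^{2d/3}}\le\varepsilon$. On a compact subinterval of any of them, Hölder's inequality, (3.1) and energy conservation give
$$\|f\|_{L^1L^2}\le\varepsilon\|u\|_{L^2L^{b_6}}\le C\varepsilon\big(E^{1/2}+\|f\|_{L^1L^2}\big).$$
Hence $\|f\|_{L^1L^2}+\|u\|_{L^2L^{b_6}}\lesssim E^{1/2}$ on each interval. By the continuation criterion, $u$ is global and scatters. Letting $I\uparrow\mathbb R$ in (4.5) and (5.1) gives (1.1).

Summing squares over the intervals gives $\|u\|_{L^2L^{b_6}}\lesssim E^{1/2}(1+E)$, which is (1.2) for $a=2$. The case $a=d-1$ is (5.1), and the case $a=\infty$ is Sobolev embedding. Hölder interpolation gives the other cases. Taking $a=b=2(d+1)/(d-2)$, for which $\theta(a)=\theta_d$, gives the upper bound in (1.3).

For the lower bound, fix $\phi\in C_c^\infty(B(0,1))$ such that $(\phi,0)$ has energy $1/2$. Take
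$$u(0)=\sum_{j=1}^n\phi(\cdot-x_j),\qquad u_t(0)=0,$$
with the $x_j$ so far apart that the balls $B(x_j,1)$ are disjoint and the energy is at most $n$. Then $\|u(t)-u(0)\|_2\le|t|\sqrt{2n}$.

Let $\mathcal O$ be the union of these balls. For $|t|\le\|\phi\|_2/4$ we have $\|u(t)\|_{L^2(\mathcal O)}^2\gtrsim n$, while $|\mathcal O|\sim n$. Hölder's inequality gives $\int|u(t)|^{2(d+1)/(d-2)}dx\gtrsim n$ for these times. Hence $\Lambda(n)\gtrsim n^{(d-2)/(2(d+1))}$. Since $\Lambda$ is nondecreasing, (1.3) follows. $\square$

## 7. Proof of Theorem 2

We first show that $U$ also controls the differentiated nonlinearity:
$$\|Uv\|_{b_3'}+\big\|(|x|^{-4}*|uv|)u\big\|_{b_3'}\lesssim\|U\|_{2d/3}\|v\|_{b_3}.\tag{7.1}$$
The bound on the first term is Hölder's inequality, since $\frac3{2d}+\frac2{b_3}=1$. For the second, let $v^*$ be the square root of the Hardy–Littlewood maximal function of $v^2$. By (5.2) and Cauchy–Schwarz on each ball,
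$$\begin{aligned}\iint\frac{|uv|(x)\,|uw|(y)}{|x-y|^4}\,dx\,dy&\lesssim\int v^*(x_0)w^*(x_0)\int_0^\infty\Big(\int_{B(x_0,R)}u^2\Big)\frac{dR}{R^5}\,dx_0\\&=\frac14\int Uv^*w^*.\end{aligned}$$
Since $b_3>2$, we have $\|v^*\|_{b_3}\lesssim\|v\|_{b_3}$. So (7.1) follows by duality.

We now use an iteration of the kind introduced in [T2]. For a compact interval $J\subset[0,T_+)$, put
$$y(t)=\|\nabla_{t,x}u(t)\|_{\dot H^{1/2}},\qquad Y(J)=\sup_Jy+\|\nabla u\|_{L^4(J;L^{b_3})},\qquad\beta(J)=\|U\|_{L^2(J;L^{2d/3})}.$$
We have $\nabla f=(V*u^2)\nabla u+2(V*(u\nabla u))u$. By (3.3), (3.4) and (7.1), for $0<\delta\le1$,
$$\|\nabla f\|_{L^{4/3}(J;L^{b_3'})}\lesssim g(\delta)\beta(J)Y(J)+g(1)\delta^{1/2}Y(J)^3.\tag{7.2}$$
By (3.2), there is $C_0=C_0(d,g(1))\ge1$ such that
$$Y(J)\le C_0\big[y(\min J)+g(\delta)\beta(J)Y(J)+\delta^{1/2}Y(J)^3\big].\tag{7.3}$$

Set $y_j=(4C_0)^j(1+y(0))$, and define $\delta_j\in(0,1)$ by $C_0\delta_j^{1/2}y_{j+1}^2=\frac14$. Let $\tau_0=0$. Given $\tau_j$, let $\tau_{j+1}$ be the first time at which
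$$C_0\,g(\delta_j)\,\beta([\tau_j,\tau_{j+1}])=\tfrac14.$$
If there is no such time before $T_+$, put $\tau_{j+1}=T_+$ and stop.

Suppose that $y(\tau_j)\le y_j$. Let $J=[\tau_j,t]$ with $t\le\tau_{j+1}$ and $t<T_+$. If $Y(J)\le y_{j+1}$, then (7.3) with $\delta=\delta_j$ improves this to
$$Y(J)\le2C_0y_j=\tfrac12y_{j+1}.$$
By continuity in $t$, this bound holds for all such $J$. By induction, it holds at every stage $j$.

The process must stop. Otherwise (5.4) would give $\sum_jg(\delta_j)^{-2}\lesssim C_0^2E^2$. But $\delta_j/\delta_{j+1}=(4C_0)^4$ and $g$ is nonincreasing, so
$$\int_0^{\delta_0}\frac{dr}{r\,g(r)^2}\le4\log(4C_0)\sum_jg(\delta_j)^{-2}<\infty.$$
This contradicts (1.4).

Therefore $Y$ is bounded on $[0,T_+)$, and (7.2) gives $\nabla f\in L^{4/3}L^{b_3'}$ there. By (3.3) and Young's inequality,
$$\|V*u^2\|_{L^2L^{2d/3}}\lesssim g(1)\big(\|U\|_{L^2L^{2d/3}}+\|\nabla u\|_{L^4L^{b_3}}^2\big)<\infty.$$
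The subdivision argument of Section 6, with $V*u^2$ in place of $U$, gives $f\in L^1L^2$ on $[0,T_+)$. The continuation criterion and time reversal give global existence and scattering. Finally, (1.1) follows from (4.5) and (5.1). $\square$

## 8. Proof of Theorem 3

It suffices to work on a compact interval $I=[t_0,t_1]$.

**The case $d=4$.** Since $\operatorname{tr}N=uf=u^4$, we have $k=\mu+2\ell=\int_Iu_t^2\,dt\ge0$. Proposition 2.2(b) and Lemma 4.1 give $\int m(\mu+k)\lesssim E^2$. For almost every $x$,
$$\sup_Iu^2\le u(t_0)^2+2\sqrt{mk},\qquad\int_I|u|^3\,dt\le\sqrt{m\mu}.$$
Therefore
$$\int_I\!\int|u|^5\le\Big(\|u(t_0)\|_4^2+2\|\sqrt{mk}\|_2\Big)\|\sqrt{m\mu}\|_2\lesssim E^2.$$

**The case $d=5$.** This is (5.1).

**The case $d\ge6$.** On any interval $J\subset I$, the Strichartz estimates [GV, KT] and the fractional chain rule [CW] give
$$\begin{aligned}\|u\|_{L^2L^{b_6}}+\||\nabla|^{1/2}u\|_{L^\kappa_{t,x}}&\lesssim E^{1/2}+\||\nabla|^{1/2}f\|_{L^{\kappa'}_{t,x}}\\&\lesssim E^{1/2}+\|u\|_S^{4/(d-2)}\||\nabla|^{1/2}u\|_{L^\kappa_{t,x}}.\end{aligned}$$
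Suppose that $\|u\|_{S(J)}=\varepsilon$, a small dimensional constant. Then $\|u\|_{L^2(J;L^{b_6})}\lesssim E^{1/2}$, and Hölder interpolation gives
$$\varepsilon\lesssim E^{\theta_d/2}\,\|u\|_{L^{d-1}(J;L^{2(d-1)/(d-3)})}^{1-\theta_d}.$$
By (5.1), the number of nonoverlapping such intervals is at most
$$CE^{\frac{d-1}{2(1-\theta_d)}}=CE^{(d+1)(d-3)/6}.$$
Partition $I$ into such intervals and at most one further interval of smaller $S$-norm. Summing over the partition proves the theorem. $\square$
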